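\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Scalar-flat K\"ahler resolutions]{Every Calabi-Yau cone has \\ a scalar-flat K\"ahler resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Ricci-flat K\"ahler cone with smooth link, of complex dimension $n\ge 2$, has a resolution carrying a complete scalar-flat K\"ahler metric asymptotic to the cone. In particular, every isolated quotient singularity $\CC^n/\Gamma$ has a scalar-flat K\"ahler ALE resolution. This settles a problem raised by Arezzo-Pacard, solved for $n=2$ by Calderbank-Singer and Lock-Viaclovsky, and removes the hypothesis on local models from the Arezzo-Pacard desingularization theorem.

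We also give groups $\Gamma$ for which $\CC^n/\Gamma$ has no resolution of Fano type.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a \emph{Calabi-Yau cone} of complex dimension $n \ge 2$, by which we mean a Ricci-flat K\"ahler cone over a compact connected smooth manifold, together with its vertex $o$. Its K\"ahler form is $\beta = dd^c r^2$, where $dd^c=\sqrt{-1}\partial\ov{\partial}$ and $r$ is a constant multiple of the distance to $o$. The basic examples are the flat cones $\CC^n/\Gamma$, for finite groups $\Gamma \subset U(n)$ acting freely on the unit sphere.

The cone $Z$ is a normal affine variety \cite{vC2}. A \emph{resolution} is a projective birational morphism $\pi: X \rightarrow Z$ from a smooth variety which is an isomorphism over $Z \setminus \{o\}$. Given a K\"ahler form $\omega$ on $X$ with Ricci form $\rho$, the metric $\omega_{\varphi} = \omega + dd^c \varphi$ is scalar-flat precisely when
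\begin{equation} \label{main}
\omega_{\varphi}^n = e^F \omega^n, \qquad \Delta_{\varphi} F = \tr_{\varphi} \rho.
\end{equation}
Here $\tr_{\varphi}$ is the trace with respect to $\omega_{\varphi}$ and $\Delta_{\varphi} = \tr_{\varphi} dd^c$. We seek solutions of this fourth order equation for which $\omega_{\varphi}$ is asymptotic to $\beta$. When $Z=\CC^n/\Gamma$ such metrics are called asymptotically locally Euclidean (ALE).

If $Z$ has a crepant resolution then there are Ricci-flat solutions, by the work of Kronheimer \cite{Kr}, Joyce \cite{Jo}, van Coevering \cite{vC1}, Goto \cite{Go} and Conlon-Hein \cite{CH}. Many cones have no crepant resolution, and for these less is known. LeBrun \cite{LeB}, Simanca \cite{Si} and Pedersen-Poon \cite{PP} found explicit solutions when $\Gamma$ consists of scalar matrices. For $n=2$, Calderbank-Singer \cite{CS} treated all cyclic groups and Lock-Viaclovsky \cite{LV} all the remaining ones; see also Han-Viaclovsky \cite{HV}. In higher dimensions, Apostolov-Rollin \cite{AR} obtained further cyclic groups by gluing. Uniqueness in the ALE case is studied by Yao \cite{Ya}.

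These metrics are the local models needed to desingularize K\"ahler spaces of constant scalar curvature, as in the theorems of Arezzo-Pacard \cite{AP} for orbifolds and Arezzo-Spotti \cite{AS} for conical singularities. Arezzo-Pacard pointed out that the existence of a scalar-flat K\"ahler ALE resolution of $\CC^n/\Gamma$ is unknown for general $\Gamma$, and that this is what keeps their theorem from being a general existence result. Rollin-Singer \cite[Question 6.1]{RS} asked the corresponding question for a given resolution. We show that a scalar-flat resolution exists for every $\Gamma$, and in fact for every Calabi-Yau cone.

\begin{theorem} \label{maintheorem}
Let $(Z, \beta)$ be a Calabi-Yau cone of complex dimension $n \ge 2$. Then there is a resolution $X \rightarrow Z$ and a complete scalar-flat K\"ahler metric on $X$ which, outside a compact set, has the form $\beta + dd^c \varphi$ with
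\begin{equation} \label{decay}
|\nabla^k \varphi| = O(r^{2-\tau-k}) \quad \textrm{for all } k \ge 1 \textrm{ and all } \tau < 2n-2.
\end{equation}
In particular, $\CC^n/\Gamma$ has a scalar-flat K\"ahler ALE resolution for every finite group $\Gamma \subset U(n)$ acting freely on the unit sphere.
\end{theorem}

The cone is allowed to be irregular. Inserting the ALE metrics of Theorem \ref{maintheorem} into the gluing theorem \cite[Theorem 1.3 and Lemma 7.2]{AP}, whose remaining hypothesis is the existence of such a metric for each singular point, we obtain:

\begin{corollary} \label{cor}
Let $M$ be a compact K\"ahler orbifold of dimension $n \ge 2$ with isolated singularities and constant scalar curvature. If no nonzero holomorphic vector field on $M$ vanishes somewhere, then $M$ has a smooth resolution which admits K\"ahler metrics of constant scalar curvature.
\end{corollary}

Boucksom-Jonsson-Trusiani \cite{BJT} reached conclusions of this kind by a variational method, which needs no local models and allows log terminal singularities, under the assumption that there is a resolution \emph{of Fano type}. We will see that this assumption can fail for an isolated quotient singularity (Proposition \ref{propexample}).

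\begin{remark}
Both the resolution and the K\"ahler class in Theorem \ref{maintheorem} are chosen by us. We make a weighted blow-up of the vertex, resolve the cyclic quotient singularities that remain, and give the divisors of the second step small volume. This is the pattern of the gluing constructions in \cite{LV, AR}. In our case the remaining singularities need not be isolated and no model metrics are available for them, so we argue by \emph{a priori} estimates. We make no claim about arbitrary resolutions, or about cones that are scalar-flat but not Ricci-flat.
\end{remark}

The main estimate, Lemma \ref{lemmakey}, is based on an idea of Chau-Weinkove \cite{CW}. For the real fourth order equation $U^{ij} w_{ij}=f$, they compare the solution with an auxiliary one, integrate by parts twice and use the concavity of the determinant. A quantity of degree $n$ is then bounded by terms of lower degree, and for $n \ge 2$ this gives an estimate which depends on $f$ only through $\| f\|_{L^1}$. In our problem $\log (\omega_{\varphi}^n/\beta^n)$ solves an equation of the same shape. The role of $f$ is played by a measure on the exceptional divisor, whose total mass is controlled by cohomology. Our auxiliary function solves a complex Monge-Amp\`ere equation, a device used in the work of Chen-Cheng \cite{CC1}, Guo-Phong-Tong \cite{GPT} and Guo-Phong-Sturm \cite{GPS}. The use of singular weights coming from a Fano type condition is taken from \cite{BJT}, and the higher order estimates are those of Chen-Cheng \cite{CC1, CC2} and Cheng-Xu \cite{CX}.

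In Section \ref{section2} we solve (\ref{main}) on any $(X, \omega)$ satisfying three conditions (A1)-(A3). In Section \ref{section3} we construct such a pair for every $Z$, and give the examples with no resolution of Fano type.

We end with our conventions. We write $X_R = \{ r < R\} \subset X$ and $Z_R = \{ r<R \} \subset Z$. Unless stated otherwise, $\nabla$ and all $L^q$ norms are taken with respect to $\beta$. The space $C^{k,\alpha}_b$ is the usual weighted H\"older space of functions with $|\nabla^j u| = O(r^{b-j})$ at infinity, and $C^{\infty}_b = \bigcap_k C^{k,\alpha}_b$. The letter $C$ stands for a constant which depends only on the fixed data, and not on $\varphi$ or on the parameters $t$, $L$ below.

\section{Proof of Theorem \ref{maintheorem}} \label{section2}

We recall from \cite[Section 3]{vC2} that $Z$ embeds in an affine space so that the dilations act diagonally with positive weights. The link has finite fundamental group by Myers' theorem. Hence for some $m \ge 1$ there is a parallel $m$-canonical form $\Omega$ on $Z \setminus \{o\}$ with $\beta^n = |\Omega|^{2/m}$.

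Let $\pi: X \rightarrow Z$ be a resolution for which $E = \pi^{-1}(o)$ is a divisor. Let $E_i$ be its components and $s_i$ their defining sections, with smooth Hermitian norms. Let $\omega$ be a K\"ahler form on $X$ with $\omega = \beta$ on $\{ r \ge r_0\}$, where $r_0 \ge 1$. Since $Z_1$ has finite volume, $\Omega$ is meromorphic on $X$, and so
\begin{equation} \label{J}
J := \log \frac{\beta^n}{\omega^n} = \sum_i a_i \log |s_i|^2 + (\textrm{smooth})
\end{equation}
for rational numbers $a_i$. We have $dd^c J = \rho$ on $X \setminus E$, and $J=0$ on $\{ r \ge r_0\}$. The coordinate functions of $Z$ vanish on $E_i$, so near $E$ a power of $r$ is bounded by $C|s_i|$. Therefore
\begin{equation} \label{Jlog}
|J| \le C(1+ |\log r|).
\end{equation}
For an effective real divisor $B=\sum b_i E_i$ put
$$\cA(B) = 2\pi \sum_i b_i \int_{E_i} \omega^{n-1}, \qquad \log|s_B|^2 = \sum_i b_i \log |s_i|^2,$$
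and let $K = \sum |a_i| E_i$. We assume that the following hold for some $q>1$.
\begin{enumerate}
\item[(A1)] There is a plurisubharmonic function $\chi$ on $X$, smooth off $E$, and an effective real divisor $D$ supported in $E$, such that $\chi - J + \log |s_D|^2$ is locally bounded above and $e^{-\chi} \in L^q(X_{r_0})$.
\item[(A2)] There is a quasi-plurisubharmonic function $\psi$ on $X$, smooth off $E$, and a constant $\Lambda \ge 0$, such that $\rho + dd^c \psi \ge - \Lambda \omega$ and $e^{-\psi - J} \in L^q(X_{r_0})$.
\item[(A3)] $\displaystyle{\big(1 + \Lambda \cA(K)^{1/(n-1)}\big) \Lambda^{n-1} \cA(D) \le c_0}$.
\end{enumerate}
The constant $c_0>0$ is specified in (\ref{c0}) and depends only on $Z$ and $q$. Since $\psi$ is locally bounded above, (A2) implies that $e^{-J} \in L^q(X_{r_0})$.

Fix $\alpha \in (0,1)$. For $t \in [0,1]$ we consider the equations
\begin{equation} \label{path}
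\omega_{\varphi}>0, \qquad \omega_{\varphi}^n = e^F \omega^n, \qquad \Delta_{\varphi} F = t \tr_{\varphi} \rho, \qquad \varphi \in C^{4, \alpha}_{1/2}(X).
\end{equation}
Solutions are smooth by elliptic regularity, and $\omega_{\varphi}$ is scalar-flat on $\{ r \ge r_0 \}$ for every $t$. Most of this section is devoted to the next result.

\begin{theorem} \label{thmapriori}
Assume (A1)-(A3). After adding a constant, every solution of (\ref{path}) satisfies
$$\| \varphi \|_{C^{5,\alpha}_{1/4}(X)} \le C \quad \textrm{and} \quad \omega_{\varphi} \ge C^{-1} \omega.$$
\end{theorem}

We will use the following known results. Here $\mathbb{B}$ is the unit ball in $\CC^n$.
\begin{enumerate}
\item[(R1)] (Ko\l odziej \cite{Ko}; \AA hag-Cegrell-Ko\l odziej-Pham-Zeriahi \cite{ACKPZ}.) If $0 \le g \in L^p(\mathbb{B})$ with $p>1$, there is a plurisubharmonic $v \in C(\ov{\mathbb{B}})$ with $(dd^c v)^n = g\, dV$ and $v=0$ on $\partial \mathbb{B}$. It satisfies $\sup |v| \le C_{n,p} \| g\|_{L^p}^{1/n}$, and $|\{ v < -s \}| \le C_n \exp (-c_n s \| g\|_{L^1}^{-1/n})$ for $s>0$.
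\item[(R2)] (See \cite{Di}.) If $v$ is bounded and plurisubharmonic, $\omega'$ is K\"ahler and $(dd^c v)^n \ge f^n (\omega')^n$ with $f \ge 0$ bounded, then $\Delta_{\omega'} v \ge nf$ as distributions.
\item[(R3)] (Chen-Cheng \cite[Section 3]{CC2}.) On a compact K\"ahler manifold $(\hat{X}, \hat{\omega})$, let $\phi$ be a smooth K\"ahler potential with $\sup \phi=0$, $\hat{\omega}_{\phi}^n = e^{\hat{F}} \hat{\omega}^n$ and $\Delta_{\phi} \hat{F} = -f + \tr_{\phi} \eta$, where $\eta$ is a smooth closed real $(1,1)$-form. Then $\sup |\hat{F}|$ and $\| \phi \|_{C^{3,\alpha}}$ are bounded in terms of $\hat{\omega}$, $\alpha$, $\sup |f|$, $\sup |\eta|$ and an upper bound for $\int \hat{F} \hat{\omega}_{\phi}^n$.
\item[(R4)] (Chen-Cheng \cite[Section 6]{CC1}.) Let $dd^c u$ be a scalar-flat K\"ahler metric on $\mathbb{B}$. Bounds in $L^p(\mathbb{B})$ for the matrix $(u_{i\ov{j}})$ and its inverse, with $p>3n(n-1)$, give bounds for both matrices in every $C^k(\frac{1}{2} \mathbb{B})$.
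\item[(R5)] (Cheng-Xu \cite[Theorem 1.4 and Section 3]{CX}.) Let $u_0$ be smooth and strictly plurisubharmonic near $\ov{\mathbb{B}}$, and let $p<\infty$. There are $\delta, C>0$ such that every smooth plurisubharmonic $u$ with $|u-u_0| \le \delta$ and $|\det (u_{i\ov{j}}) -1| \le \delta$ on $\mathbb{B}$ satisfies $\| u\|_{W^{2,p}(\frac{1}{2}\mathbb{B})} \le C$.
\item[(R6)] (See \cite[Section 2]{CH}.) For a metric on $X$ converging to $\beta$ at a polynomial rate, the Laplacian $C^{k+2, \alpha}_b \rightarrow C^{k,\alpha}_{b-2}$ is an isomorphism if $2-2n<b<0$. If $0<b<1$ it is onto and its kernel consists of the constants. (There is no exceptional weight in $(0,1)$, by Lichnerowicz's eigenvalue bound on the link.) Moreover the Euclidean Sobolev inequality holds on $(X, \omega)$ \cite{He}.
\end{enumerate}

Let $\varphi$ be a solution of (\ref{path}). The words harmonic and subharmonic will refer to $\Delta_{\varphi}$ in the next two lemmas. Write
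$$h = \frac{\omega_{\varphi}^n}{\beta^n} = e^{F-J}, \qquad G = F - tJ,$$
so that $G$ is harmonic on $X \setminus E$ and $G=F$ on $\{ r \ge r_0\}$.

Fix $R \ge e$. For a Borel set $W \subset X_R$ let $w_W \ge 0$ solve $\Delta_{\varphi} w_W = -n 1_W$ in $X_R$ with zero boundary values, and define
$$V(W) = \int_W \omega_{\varphi}^n, \qquad N(W) = \sup_{X_R} w_W.$$
By the maximum principle, $N$ is monotone and subadditive. For an effective divisor $B$ supported in $E$, let $\cG_B \ge 0$ be the function which is harmonic on $X_R \setminus B$, vanishes on $\partial X_R$, and differs from $-\log |s_B|^2$ by a smooth function. Everything rests on the following lemma.

\begin{lemma} \label{lemmakey}
There are constants $C_0, C_1 \ge 1$, depending only on $Z$ and $q$, with the following property. Suppose that $\| h\|_{L^q(W)} \le e^Q$ with $Q \ge \log R$. Then
\begin{equation} \label{k1}
N(W) \le C_0 Q\, V(W)^{1/n} + 1.
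\end{equation}
If also $\cG_B \ge k>0$ on $W$, then
\begin{equation} \label{k2}
k V(W) \le \cA(B) N(W) \quad \textrm{and} \quad N(W) \le C_1 \left( \frac{\cA(B) Q^n}{k} \right)^{1/(n-1)} + 2.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $V:=V(W)>0$. By Noether normalization there is a finite morphism $\Phi: Z \rightarrow \CC^n$ with $\Phi(\ov{Z_1}) \subset \mathbb{B}$. Write $\Phi^* dV = j \beta^n$. On a resolution where the divisors of $\Omega$ and $\Phi^*(dz_1 \wedge \cdots \wedge dz_n)$ have normal crossings, one sees that $j^{-\ve}$ is integrable over $Z_1$ for small $\ve>0$. The push-forward by $\Phi$ of a measure $f \beta^n$ on $Z_1$ has density $g(y) = \sum_{\Phi(x)=y} f(x)/j(x)$. So by H\"older's inequality, for some $q' \in (1,q)$,
$$\int_{\mathbb{B}} g^{q'} dV \le (\deg \Phi)^{q'-1} \int_{Z_1} f^{q'} j^{1-q'} \beta^n \le C' \| f\|_{L^q}^{q'}.$$
In this proof $C'$ and $c'$ are positive constants depending only on $Z$ and $q$.

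Let $\Phi_R : X_R \rightarrow \mathbb{B}$ be the composition of $\pi$, the dilation by $1/R$ and $\Phi$, and let $g\, dV$ be the push-forward of $1_W \omega_{\varphi}^n$ by $\Phi_R$. Then
$$\| g\|_{L^1} = V, \qquad \| g\|_{L^{q'}} \le C' R^{2n} e^Q \le C' e^{(2n+1)Q}.$$
Let $v$ and $v_s$ be the solutions given by (R1) for the densities $g$ and $1_{\{ v<-s\}} g$. The comparison principle on $\{ v<-s\}$ gives $v + s \ge v_s$. Fixing $p \in (1,q')$ and using both estimates of (R1) with H\"older's inequality, we get
$$\sup |v| \le s + C' \left( e^{(2n+1)Q} \exp (-c' s V^{-1/n}) \right)^{1/n}.$$
For $s = C_0 Q V^{1/n}$ with $C_0$ large, the last term is at most $1$, since $Q \ge 1$.

The function $\tilde{v} = v \circ \Phi_R \le 0$ is continuous and plurisubharmonic. Outside a proper analytic subset, $\Phi_R$ is a local biholomorphism and $(dd^c \tilde{v})^n \ge 1_W \omega_{\varphi}^n$. By (R2) we have $\Delta_{\varphi} \tilde{v} \ge n 1_W$ there, and hence on all of $X_R$, because $\Delta_{\varphi} \tilde{v}$ is a nonnegative measure. The maximum principle gives $w_W \le - \tilde{v}$, which proves (\ref{k1}).

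By the Poincar\'e-Lelong formula, $dd^c \cG_B \wedge \omega_{\varphi}^{n-1} = - 2\pi [B] \wedge \omega_{\varphi}^{n-1}$. Both $w_W$ and $\cG_B$ vanish on $\partial X_R$, and $w_W \in W^{2,p}$ for all $p<\infty$. Two integrations by parts give
$$k V \le \int_W \cG_B\, \omega_{\varphi}^n = - \int_{X_R} \cG_B\, dd^c w_W \wedge \omega_{\varphi}^{n-1} = 2\pi \int_B w_W\, \omega_{\varphi}^{n-1} \le \cA(B) N(W),$$
where we used $\int_B \omega_{\varphi}^{n-1} = \int_B \omega^{n-1}$. If $N(W) \ge 2$, then (\ref{k1}) now yields
$$N(W)^n \le (2C_0 Q)^n V \le \frac{(2C_0Q)^n \cA(B)}{k} N(W).$$
The left side has degree $n \ge 2$ in $N(W)$ and the right side is linear. This gives (\ref{k2}) with $C_1 = (2C_0)^{n/(n-1)}$.
\end{proof}

The constant in (A3) is
\begin{equation} \label{c0}
c_0 = \frac{1}{48} (16 C_1)^{-n}.
\end{equation}

Fix $\ve_0>0$ so small that $|\nabla^2 u| \le \ve_0$ implies $\frac{1}{2} \beta \le \beta + dd^c u \le 2\beta$ and $|\log ((\beta+dd^cu)^n/\beta^n)| \le 1$. Let $L_0 > r_0$ be a large uniform constant, which is fixed in the next proof. We call a number $L \ge L_0$ \emph{admissible} for $\varphi$ if
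\begin{equation} \label{admissible}
|\nabla^2 \varphi| \le \ve_0 (L/r)^{3/2} \quad \textrm{on } \{ r \ge L\}.
\end{equation}
Since $\varphi \in C^{4,\alpha}_{1/2}$, the admissible numbers form a closed half-line. Our aim is to bound its endpoint. We begin with estimates in terms of $L$.

\begin{lemma} \label{lemmaL}
Let $L$ be admissible, put $\lambda = \log L$, and normalize $\varphi$ by $\min_{\partial X_L} \varphi=0$. Write $\Theta = \sup_{X_L} \varphi + L^2/\lambda$. Then:
\begin{enumerate}
\item[(i)] $|F| \le 1 + C \log (L/r)$ on $\{ r_0 \le r \le L\}$.
\item[(ii)] $V(\{ r \ge r_0, \ |F| > 1/\lambda \}) \le C \lambda^4$.
\item[(iii)] $\| h\|_{L^q(X_{r_0})} \le e^{C\Theta}$, \ $V(X_{r_0}) \le C \lambda \Theta$ \ and \ $\inf_{X_L} \varphi \ge - C\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\log r$ is plurisubharmonic, the functions $\pm G + C \log (r/L)$ are subharmonic on $X_L \setminus E$. They are at most $1$ on $\partial X_L$, and by (\ref{Jlog}) they tend to $-\infty$ along $E$ if $C$ is large. This gives (i). In particular $|F| \le C\lambda$ on $\{ r \ge r_0\}$.

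We apply Lemma \ref{lemmakey} with $R = L^2$, and write $\kappa = 1/\lambda$. If $L_0$ is large then (\ref{admissible}) gives $|F| \le CL^{-3/2} \le \kappa/2$ on $\{ r \ge R\}$. By (\ref{J}), the function $G - t \sum a_i \cG_{E_i}$ is smooth and harmonic on $X_R$, so it is bounded in absolute value by $\kappa/2$. Hence
\begin{equation} \label{GK}
\cG_K \ge k/2 \quad \textrm{on } \{ |G|>k\}, \quad \textrm{for every } k \ge \kappa.
\end{equation}
Let $W$ be the set in (ii). We may use (\ref{k2}) with $B=K$, $k = \kappa/2$ and $Q = C\lambda$. This gives $N(W) \le C \lambda^{(n+1)/(n-1)} \le C\lambda^3$ and then $V(W) \le C\lambda^4$, proving (ii).

For (iii), define
$$W^* = X_{r_0} \cup \{ G> \kappa\}, \qquad w^* = w_{W^*}, \qquad N^* = N(W^*).$$
Put $\ve = e^{\kappa/n}-1 \le C/\lambda$. The function $r^2$ is continuous and plurisubharmonic on $X$, and
$$\Delta_{\varphi} \big( \ve (r^2 - L^2) - w^* - \varphi \big) \ge \tr_{\varphi} (\omega + \ve \beta) + n 1_{W^*} - n \ge 0.$$
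Indeed, outside $W^*$ we have $\omega=\beta$ and $\omega_{\varphi}^n \le (1+\ve)^n \beta^n$, so the arithmetic-geometric means inequality applies. The maximum principle on $X_L$ gives
\begin{equation} \label{lower}
\inf_{X_L} \varphi \ge - N^* - CL^2/\lambda.
\end{equation}

Next let $M = \max (0, \sup_{X_{r_0}} (F + t\psi))$. On $X_{r_0}$ we have $h \le e^M (e^{-J} + e^{-\psi - J})$. So for a suitable $C \ge 2$ the number
$$Q = M + C\lambda \quad \textrm{satisfies} \quad \| h \|_{L^q(X_R)} \le e^Q, \quad Q \ge \log R.$$
By (A2), on $X_{r_0}$,
$$\Delta_{\varphi} (F + t\psi - \Lambda \varphi - \Lambda w^*) = \tr_{\varphi} \big( t (\rho + dd^c \psi) + \Lambda \omega \big) \ge 0.$$
Since $F + t\psi \le C\lambda$ on $\partial X_{r_0}$, it follows that $M \le C\lambda + \Lambda (\sup_{X_L} \varphi - \inf_{X_L} \varphi + N^*)$. With (\ref{lower}) this becomes
\begin{equation} \label{Qbound}
Q \le 2\Lambda N^* + C\Theta.
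\end{equation}

We now bound $N^*$ in terms of $Q$. Set
$$\mu = \cA(K)^{1/(n-1)}, \qquad \delta = \frac{1}{768\, C_1 (1+ \Lambda \mu)}, \qquad T = \delta Q.$$
We have $T \ge \kappa$ if $L_0$ is large. Up to a null set, $W^*$ is covered by the following subsets of $X_R$:
\[
\begin{split}
W_0 & = X_{r_0} \cap \{ G \le \kappa \}, \\
W_k & = \{ k < G \le 2k \} \quad \textrm{for } k = \kappa, 2\kappa, 4\kappa, \ldots \textrm{ with } k \le T, \\
W' & = \{ G>T, \ \cG_D \le T\}, \qquad W'' = \{ \cG_D > T\}.
\end{split}
\]
Note that $h \le e^G (1+ e^{-J})$. Hence $V(W_0) \le C$, and (\ref{k1}) gives $N(W_0) \le C\lambda$. For the same reason $\| h\|_{L^q(W_k)} \le e^{2k + C\lambda}$. By (\ref{GK}) and (\ref{k2}),
\begin{equation} \label{dyadic}
\begin{split}
N(W_k) \le {} & C_1 \mu \left( \frac{2 (2k + C\lambda)^n}{k} \right)^{1/(n-1)} + 2 \\
\le {} & 16\, C_1 \mu k + C (\lambda^n/k)^{1/(n-1)} + 2.
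\end{split}
\end{equation}

To deal with $W'$ we use (A1). The function $G + t\chi - \cG_D$ is subharmonic on $X_{r_0} \setminus E$. It is at most $F + t(\chi - J - \cG_D)$, which is bounded above. Adding a small multiple of $\log r$ and letting the multiple tend to zero, we see that the maximum principle applies, and so $G + t\chi - \cG_D \le C\lambda$ on $X_{r_0} \setminus E$. Therefore on $W' \cap X_{r_0}$,
$$h = e^{G + t\chi} e^{-t\chi - (1-t) J} \le e^{T + C\lambda} (e^{-\chi} + e^{-J}).$$
Outside $X_{r_0}$ we have $h \le e^{C\lambda}$. Thus $\| h\|_{L^q(W')} \le e^{T+C\lambda}$, and $N(W')$ satisfies the bound (\ref{dyadic}) with $k=T$. Finally, (\ref{k2}) with $B=D$ gives
$$N(W'') \le C_1 (\cA(D)/\delta)^{1/(n-1)} Q + 2.$$

There are at most $C \log Q$ sets in the cover, and the values of $k$ add up to at most $2T$. Summing, we obtain
\begin{equation} \label{Nbound}
N^* \le C_1 \left( 48 \mu \delta + (\cA(D)/\delta)^{1/(n-1)} \right) Q + C (\lambda^3 + \log Q).
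\end{equation}
The choice of $\delta$ gives $48 C_1 \Lambda \mu \delta \le 1/16$, while (A3) and (\ref{c0}) give
$$C_1 \Lambda (\cA(D)/\delta)^{1/(n-1)} \le 1/16.$$
Hence $2\Lambda N^* \le Q/4 + C(\lambda^3 + \log Q) \le Q/2 + C\lambda^3$. By (\ref{Qbound}) we conclude that $Q \le C\Theta$, and then $N^* \le C\Theta$ by (\ref{Nbound}). This proves the first and, by (\ref{lower}), the third inequality of (iii). For the second, (\ref{GK}) and (\ref{k2}) give $V(X_{r_0}) \le V(W_0) + 2\lambda \cA(K) N^*$.
\end{proof}

We need two lemmas about scalar-flat metrics on subsets of the cone. If $\beta + dd^c u>0$, we write $F_u = \log ((\beta + dd^c u)^n/\beta^n)$ and let $\Delta_u$ be the Laplacian of this metric. The metric is scalar-flat if and only if $\Delta_u F_u=0$.

\begin{lemma} \label{lemmaext}
Let $\beta + dd^c u$ be scalar-flat on $\{ r \ge 1\}$, with $|\nabla^2 u| \le \ve_0 r^{-3/2}$ and $\nabla u \rightarrow 0$ at infinity. Then $|\nabla u| \le Cr^{-1/2}$, and for $k \ge 1$ and $\tau<2n-2$,
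$$|\nabla^k u| \le C_{k,\tau}\, r^{2-\tau-k} \quad \textrm{on } \{ r \ge 2\},$$
with constants independent of $u$. If $F_u=0$, this holds for all $\tau< 2n$.
\end{lemma}
\begin{proof}
The gradient bound follows by integrating along rays from infinity. After adding a constant, $|u| \le Cr^{1/2}$. Apply (R4) on balls of radius comparable to $r$, dilated to unit size. This bounds all derivatives of the metric on $\{ r \ge 5/4\}$ in a scale invariant way. We may then apply the Schauder estimates to the linear equations
\begin{equation} \label{linear}
\Delta_u F_u = 0, \qquad \int_0^1 \Delta_{su} u \, ds = F_u,
\end{equation}
to see that $u$ is bounded in $C^{\infty}_{1/2}$ on $\{ r \ge 3/2\}$.

Suppose that $\nabla^2 u$ is bounded in $C^{\infty}_{-\sigma}$ for some $\sigma \ge 3/2$. Then $\Delta_{\beta} F_u = (\Delta_{\beta} - \Delta_u) F_u$ is bounded in $C^{\infty}_{-2\sigma-2}$, and $\Delta_{\beta} u - F_u$ is bounded in $C^{\infty}_{-2\sigma}$. After a cut-off and a fixed dilation we may regard $F_u$ and $u$ as functions on $X$. Let $\sigma<\tau \le 2\sigma$ with $\tau<2n-2$ and $\tau \neq 2$. By (R6), $F_u$ is bounded in $C^{\infty}_{-\tau}$, and then $u$ is bounded in $C^{\infty}_{2-\tau}$ modulo constants. If $F_u=0$ only the second step is needed, and it works for $\tau<2n$. Finitely many repetitions prove the lemma.
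\end{proof}

\begin{lemma} \label{lemmareg}
Let $\beta + dd^c u_j$ be scalar-flat K\"ahler metrics on a relatively compact open subset $U$ of $Z \setminus \{o\}$. Suppose that $u_j \rightarrow 0$ uniformly, and that the functions $F_j = F_{u_j}$ are uniformly bounded and tend to zero in measure. Then $u_j \rightarrow 0$ in $C^{\infty}_{\mathrm{loc}}(U)$.
\end{lemma}
\begin{proof}
Since $\beta$ is Ricci-flat, we may work in a small coordinate ball in which $\det (\beta_{i\ov{j}})=1$. Let $x$ be its center. Choose $a$ so that $\eta = a|z-x|^2$ exceeds $\sup_j \sup |F_j|$ on the boundary of the ball, and $b$ so that $dd^c \eta \le b \beta$. The functions $H_j = \pm F_j - \eta - b u_j$ satisfy $\Delta_{u_j} H_j \ge -bn$. Given $\ve>0$, for large $j$ the set $\{ H_j>\ve\}$ is relatively compact in the ball and contained in $\{ |F_j|>\ve/2\}$. The determinant of the coefficient matrix of $\Delta_{u_j}$ is bounded below, so Aleksandrov's estimate \cite[Theorem 9.1]{GT} gives
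$$H_j(x) \le \ve + C |\{ |F_j|>\ve/2 \}|^{1/(2n)}.$$
The constants are locally uniform in $x$. Hence $F_j \rightarrow 0$ locally uniformly.

Now (R5), applied to $r^2 + u_j$, gives local $W^{2,p}$ bounds for every $p$ and large $j$. Since the determinants are bounded below, the inverse metrics are also locally bounded in every $L^p$. By (R4) and elliptic regularity, all derivatives of $u_j$ are locally bounded, and the lemma follows.
\end{proof}

\begin{lemma} \label{lemmascale}
There is a number $L$ which is admissible for all solutions of (\ref{path}) and all $t \in [0,1]$.
\end{lemma}
\begin{proof}
If not, there are solutions $\varphi_j$ whose smallest admissible numbers $L_j$ tend to infinity. We normalize $\varphi_j$ as in Lemma \ref{lemmaL} and usually omit the index. Define $u_j(x) = L^{-2} \varphi(Lx)$ on $Z \setminus \{o\}$, where $Lx$ denotes the dilation of $x$. Then $\beta + dd^c u_j$ is scalar-flat on $\{ r \ge r_0/L\}$, and Lemma \ref{lemmaext} applies to $u_j$. By parts (i) and (ii) of Lemma \ref{lemmaL}, on each compact subset of $Z \setminus \{o\}$ the functions $F_{u_j}$ are uniformly bounded and tend to zero in measure.

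By the arithmetic-geometric means inequality,
\begin{equation} \label{amgm}
\Delta_{\omega} \varphi \ge n (e^{F/n}-1) \ge - f, \quad \textrm{where } f = \min (n, |F|).
\end{equation}
For fixed $p, \varrho \ge 1$, the convergence in measure implies $\int_{X_{\varrho L}} f^p \omega^n = o(L^{2n})$. The Sobolev inequality and Moser iteration then give
\begin{equation} \label{upper}
\sup_{X_L} \varphi \le \max_{\partial X_L} \varphi + CL \left( \int_{X_L} f^{2n} \omega^n \right)^{1/(2n)} = \max_{\partial X_L} \varphi + o(L^2).
\end{equation}
The gradient bound of Lemma \ref{lemmaext} shows that $\max_{\partial X_L} \varphi \le CL^2$, so $\Theta \le CL^2$. As $n \ge 2$, parts (ii) and (iii) of Lemma \ref{lemmaL} now give, for fixed $\varrho$,
\begin{equation} \label{volume}
\int_{X_{\varrho L}} (\omega_{\varphi}^n - \omega^n) \le C\lambda L^2 + C\lambda^4 + C (\varrho L)^{2n}/\lambda = o(L^{2n}).
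\end{equation}

By (\ref{admissible}) and (R4), a subsequence of the $u_j$ converges to a function $u$, in $C^1_{\mathrm{loc}}$ on $\{ r \ge 1\}$ and smoothly on $\{ r>1\}$. We have $F_u=0$, and hence $\Delta_{\beta} u \ge 0$. We claim that $u=0$. The flux
$$I(\varrho) = \int_{\{ r=\varrho\}} d^c u \wedge \beta^{n-1} = \lim_{j \rightarrow \infty} L^{-2n} \int_{X_{\varrho L}} dd^c \varphi \wedge \omega^{n-1}, \qquad \varrho>1,$$
is nondecreasing, and it is nonnegative by (\ref{amgm}). On the other hand, (\ref{volume}) and Stokes' theorem give
$$\int_{\{ r=\varrho\}} d^c u \wedge \sum_{i=0}^{n-1} (\beta + dd^c u)^i \wedge \beta^{n-1-i} \le 0.$$
By the last part of Lemma \ref{lemmaext}, with $n<\tau<2n$, the left side is $nI(\varrho) + O(\varrho^{2n-2\tau})$. Letting $\varrho \rightarrow \infty$ shows that $I$ vanishes identically. Hence $\Delta_{\beta} u=0$. Equality holds in the arithmetic-geometric means inequality, so $dd^c u=0$.

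Lemma \ref{lemmaext} also shows that $u$ has a limit $c$ at infinity. Suppose that $u \not\equiv c$. Then for some $\varrho>1$, one of the functions $\pm (u-c)$ has a positive maximum on $\{ r \ge \varrho\}$, attained at a point $x$ with $r(x)=\varrho$ and at no point of $\{ r>\varrho\}$. Since $\{ r<\varrho\}$ is strictly pseudoconvex and $n \ge 2$, there is a holomorphic disc centered at $x$ whose other points lie in $\{ r>\varrho\}$. This contradicts the mean value property. So $u$ is constant, and by our normalization $u=0$.

It follows that $\max_{\partial X_L} \varphi = o(L^2)$. By (\ref{upper}) we have $\Theta = o(L^2)$, and by Lemma \ref{lemmaL}(iii), $\sup_{X_L} |\varphi| = o(L^2)$. Thus $u_j \rightarrow 0$ locally uniformly on $Z \setminus \{o\}$, and by Lemma \ref{lemmareg} the convergence is smooth. Lemma \ref{lemmaext} gives $|\nabla^2 u_j| \le Cr^{-7/4}$ on $\{ r \ge 2\}$. Combining these two facts, for large $j$,
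$$|\nabla^2 u_j| \le \ve_0 (2r)^{-3/2} \quad \textrm{on } \{ r \ge 1/2\}.$$
This says that $L_j/2$ is admissible for $\varphi_j$, a contradiction.
\end{proof}

It remains to control $\varphi$ on a fixed compact set. We do this by closing up the end of $X$ and appealing to (R3).

\begin{proof}[Proof of Theorem \ref{thmapriori}]
Fix $L$ as in Lemma \ref{lemmascale} and normalize $\varphi$ as before. Lemma \ref{lemmaext} with $\tau=7/4$ gives
\begin{equation} \label{end}
|\nabla^k \varphi| \le C_k r^{1/4-k} \quad \textrm{on } \{ r \ge 2L\}, \quad \textrm{for all } k \ge 0.
\end{equation}
We have $\varphi \le C$ on $\partial X_L$ and $\Delta_{\omega} \varphi \ge -n$, so $\Theta \le C$. By Lemma \ref{lemmaL}, $|F| \le C$ on $\{ r \ge r_0\}$ and $\| h\|_{L^q(X_{r_0})} \le C$. By (\ref{Jlog}), $J$ lies in $L^p(X_{r_0})$ for every $p<\infty$. Hence
\begin{equation} \label{entropy}
\int_{X_{r_0}} F \omega_{\varphi}^n = \int_{X_{r_0}} (\log h + J) h \beta^n \le C.
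\end{equation}
By (\ref{end}) we can fix $R_1 > 4L$ and a cut-off function $\zeta$, equal to $1$ on $X_{R_1}$ and supported in $X_{2R_1}$, such that $\omega + dd^c (\zeta \varphi) \ge \frac{1}{2} \omega$ on $\{ r \ge R_1\}$.

Take a projective closure of $Z$ and resolve its singularities at infinity by blow-ups with centers at infinity. The resulting variety $\hat{Z}$ has an effective ample divisor with support $\hat{Z} \setminus Z$, namely a large multiple of the pull-back of the hyperplane at infinity minus an exceptional divisor. So there is an affine embedding of $Z$, with coordinates $z$, whose projective closure is $\hat{Z}$. The function $\xi = \log (1+|z|^2)$ is an exhaustion of $Z$. We can therefore choose $R_2>3R_1$ and constants $a>0$ and $b$ with $a\xi - b<r^2$ on $\{ r=3R_1\}$ and $a\xi - b>r^2$ on $\{ r=R_2\}$. A regularized maximum of these two potentials joins $\omega$ to a multiple of the Fubini-Study form. This gives a K\"ahler form $\hat{\omega}$ on the compact manifold $\hat{X} = X \cup (\hat{Z} \setminus Z)$ with $\hat{\omega}=\omega$ on $X_{3R_1}$.

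Apply (R3) to $\phi = \zeta \varphi - \sup (\zeta \varphi)$ with $\eta = t\, \mathrm{Ric}(\hat{\omega})$. The function $f$ there vanishes on $X_{R_1}$ and is bounded elsewhere by (\ref{end}), and $\int \hat{F} \hat{\omega}_{\phi}^n \le C$ by (\ref{entropy}). We obtain bounds for $\sup |F|$ and $\| \varphi \|_{C^{3,\alpha}}$ on $X_{R_1}$, and in particular $\omega_{\varphi} \ge C^{-1} \omega$. The Schauder estimates for the two equations in (\ref{path}) bound all higher derivatives on $X_{R_1/2}$. Together with (\ref{end}), this proves the theorem.
\end{proof}

Existence now follows from a degree argument, as for the real equations in \cite{TW, CW}. We state the result for a general pair $(X, \omega)$.

\begin{theorem} \label{thmgeneral}
If $(X, \omega)$ satisfies (A1)-(A3), then there is a smooth function $\varphi$ satisfying (\ref{decay}) such that $\omega_{\varphi}$ is a complete scalar-flat K\"ahler metric.
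\end{theorem}
\begin{proof}
Let $\mathcal{U}$ be the open subset of $C^{4,\alpha}_{1/2}/\mathbb{R}$ on which $\omega_{\varphi}>0$, and consider the smooth map
$$\Psi : [0,1] \times \mathcal{U} \rightarrow C^{0,\alpha}_{-7/2}, \qquad \Psi(t, \varphi) = \Delta_{\varphi} F - t \tr_{\varphi} \rho.$$
Its derivative in $\varphi$ is
$$\dot{\varphi} \mapsto \Delta_{\varphi}^2 \dot{\varphi} - \langle dd^c \dot{\varphi}, dd^c F - t\rho \rangle_{\omega_{\varphi}}.$$
The first term is an isomorphism by (R6). The second is a compact operator, since it factors through the inclusion $C^{4,\alpha}_{1/2} \subset C^{2,\alpha}_2$. So $\Psi(t, \cdot)$ is Fredholm of index zero. By Theorem \ref{thmapriori}, the zero set of $\Psi$ is compact.

If $\Psi(0, \varphi)=0$ then $F$ is harmonic and decays, so $F=0$. By Lemma \ref{lemmaext}, $\varphi$ has a limit at infinity. It solves the linear equation $\int_0^1 \Delta_{s\varphi} \varphi \, ds=0$, so it is constant. Thus $\Psi(0, \cdot)$ has exactly one zero, and its derivative there is the isomorphism $\Delta_{\omega}^2$.

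Fredholm maps are locally proper, so $\Psi$ is proper on the closure of a neighborhood $\mathcal{V}$ of its zero set. By Smale's theorem \cite{Sm} there are $y$ arbitrarily close to $0$ which are regular values of $\Psi$, $\Psi(0, \cdot)$ and $\Psi(1, \cdot)$ on $\mathcal{V}$. For such $y$ sufficiently small, $\Psi^{-1}(y) \cap \mathcal{V}$ is a compact one-dimensional manifold with exactly one boundary point on $\{ t=0\}$. It must have another on $\{ t=1\}$. Letting $y \rightarrow 0$ gives a solution of (\ref{path}) with $t=1$. The decay (\ref{decay}) follows from Lemma \ref{lemmaext}, and it implies completeness.
\end{proof}

Theorem \ref{maintheorem} is the combination of Theorem \ref{thmgeneral} and Proposition \ref{propres} below.

\section{Resolutions of Fano type} \label{section3}

A projective birational morphism $X \rightarrow Y$ is \emph{of Fano type} if there is an effective $\mathbb{Q}$-divisor $\Delta$ such that $(X, \Delta)$ is Kawamata log terminal (klt) and $-(K_X + \Delta)$ is relatively ample; see \cite{KM} for the terminology. If $Z$ had a resolution of Fano type, then pluri-anticanonical sections would provide a weight in (A2) with $\Lambda=0$, and (A3) would be automatic. Such a resolution need not exist. Conditions (A1)-(A3) are designed for a resolution made in two steps, with one weight for each step.

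\begin{proposition} \label{propres}
Every Calabi-Yau cone has a resolution $X$ with $E$ a divisor, and a K\"ahler form $\omega$ equal to $\beta$ outside a compact set, for which (A1)-(A3) hold.
\end{proposition}
\begin{proof}
\emph{The resolution.} Approximating the Reeb field by a rational vector in the torus that it generates, we obtain an effective $\CC^*$-action on $Z$ with positive weights. Let $\bigoplus_{k \ge 0} A_k$ be the graded coordinate ring, and let $Y \rightarrow Z$ be the associated weighted blow-up. Thus $Y$ is the blow-up of the ideal $\bigoplus_{k \ge d} A_k$ for a sufficiently divisible $d$. Let $f_j$ be homogeneous generators of this ideal. For $f \in A_d$ the hypersurface $S = \{ f=1\}$ is smooth, and $Y$ is covered by the quotients of the charts
$$S \times \CC \rightarrow Z, \qquad (x, \zeta) \mapsto \zeta \cdot x,$$
by the group of $d$-th roots of unity. The exceptional divisor $E_Y = \{ \zeta=0\}$ is irreducible, and the group acts freely at its general point. The singularities of $Y$ lie in $E_Y$, and \'etale locally $Y$ is isomorphic to $\CC^n/H$ with $H$ a finite cyclic group of diagonal matrices.

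Let $\sigma: X \rightarrow Y$ be the functorial resolution \cite[Theorem 3.36]{K2}. It is a composition of blow-ups with centers over the singular set, it commutes with \'etale maps, and algebraic group actions lift to it. So \'etale locally $\sigma$ is a toric resolution of $\CC^n/H$. The set $E = \sigma^{-1}(E_Y)$ is a divisor. Let $E_1$ be the strict transform of $E_Y$. For $i \neq 1$ we have $\dim \sigma(E_i) \le n-2$.

\emph{The K\"ahler forms.} The form $\theta = dd^c \log \sum |f_j|^2$ on $X \setminus E$ extends smoothly to $X$, as the pull-back of the Fubini-Study curvature form of the ample line bundle $\mathcal{O}_Y(1)$. The composition $X \rightarrow Z$ is the blow-up of an ideal supported at $o$, with generators $g_j$, say. Let $z$ be affine coordinates on $Z$, and for $s \in (0,1]$ put
$$u_s = \log \sum |f_j|^2 + s \log \sum |g_j|^2 + |z|^2.$$
Then $dd^c u_s$ extends from $X \setminus E$ to a K\"ahler form $\omega'_s \ge \theta$ on $X$.

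Choose $b_1>0$ and $b_2$ so that $b_1r^2 - b_2$ is less than $u_s$ on $\{ r=1\}$ and greater than $u_s$ on $\{ r=2\}$, and pass from $u_s$ to $b_1r^2-b_2$ on $\{ 1 \le r \le 2\}$ by a regularized maximum. Further out, pass from $b_1r^2-b_2$ to $r^2$ plus a constant through a function of $\log r$ with positive first and second derivatives. This gives a K\"ahler form $\omega = \omega_s' + dd^c \eta_s$, equal to $\beta$ outside a compact set, where $\eta_s$ is smooth on $X$. We have
\begin{equation} \label{areas}
\lim_{s \rightarrow 0} \int_{E_i} \omega^{n-1} = \int_{E_i} \theta^{n-1},
\end{equation}
and the limit is zero for $i \neq 1$ because $\theta$ is pulled back from $Y$.

\emph{Condition (A1).} The circle in $\CC^*$ acts by isometries, so it preserves the line spanned by $\Omega$. Hence $\zeta \in \CC^*$ multiplies $\beta^n$ by $|\zeta|^{2a}$ for some $a$, and in the charts above $\beta^n$ is $|\zeta|^{2a-2}$ times a smooth volume form. Thus $a_1 = a-1$, and $a>0$ because $Z_1$ has finite volume. Put
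$$\chi = \frac{\gamma}{d} \log \sum |f_j|^2, \qquad \gamma = \max (a-1,0).$$
In the charts, $\chi - \gamma \log |\zeta|^2$ is smooth. Since $\gamma<a$, we have $e^{-\chi} \in L^q_{\mathrm{loc}}$ for all $q>1$ close to $1$. The $f_j$ generate an invertible ideal sheaf on $X$, so $\chi = \sum \gamma_i \log |s_i|^2 + (\textrm{smooth})$, with $\gamma_1 = \gamma \ge a_1$. Therefore (A1) holds with
$$D = \sum_{i \neq 1} \max (a_i - \gamma_i, 0) E_i.$$

\emph{Condition (A2).} Let $X' \rightarrow \CC^n/H$ be one of the toric local models of $\sigma$, and let $D_l$ be the toric divisors of $X'$, which have normal crossings. The section $z_1 \partial_1 \wedge \cdots \wedge z_n \partial_n$ of $-K_{X'}$ has divisor $\sum D_l$. The function $(z_1 \cdots z_n)^{|H|}$ has divisor $\sum c_l D_l$ with every $c_l \ge 1$. For $\nu \ge \max c_l$,
$$\xi = (z_1 \cdots z_n)^{-|H|} (z_1 \partial_1 \wedge \cdots \wedge z_n \partial_n)^{\otimes \nu}$$
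is a regular section of $-\nu K_{X'}$ vanishing to order less than $\nu$ on each $D_l$. So $|\xi|^{-2p/\nu}$ is locally integrable on $X'$ for some $p>1$. Finitely many local models cover $E_Y$, and we fix $\nu$ and $p$ that work for all of them.

Choose $k \ge 0$ so that $\sigma_* \mathcal{O}_X(-\nu K_X) \otimes \mathcal{O}_Y(k)$ is generated by finitely many global sections $\xi_j$. We view these as sections of $-\nu K_X + \sigma^* \mathcal{O}_Y(k)$, measure them with $\omega$ and the Fubini-Study metric, and set
$$\Lambda = \frac{k}{\nu}, \qquad \psi = \frac{1}{\nu} \log \sum |\xi_j|^2 - \Lambda \eta_s.$$
Then $\psi$ is smooth off $E$, and
$$\rho + dd^c \psi \ge - \Lambda (\theta + dd^c \eta_s) \ge - \Lambda \omega.$$
Direct images commute with \'etale base change, so each of the sections $\xi$ above is locally a combination of the $\xi_j$ with holomorphic coefficients. Hence $e^{-p\psi}$ is locally integrable with respect to $\omega^n$. By (\ref{J}) and H\"older's inequality,
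$$e^{-q(\psi + J)} \beta^n = e^{-q\psi} e^{-(q-1)J} \omega^n$$
is locally integrable for all $q>1$ close to $1$. This gives (A2).

\emph{Condition (A3).} The numbers $q$ and $\Lambda$ and the divisors $K$ and $D$ do not depend on $s$, and so neither does $c_0$. By (\ref{areas}), $\cA(K)$ stays bounded and $\cA(D)$ tends to zero as $s \rightarrow 0$. Hence (A3) holds for all small $s$.
\end{proof}

We finish by showing that one step of Fano type is not enough, even for flat cones. Let $\ell>80^4$ be a prime with $\ell \equiv 1 \bmod 5$, and let $c$ be an integer of order $5$ modulo $\ell$. Put $\epsilon = e^{2\pi \sqrt{-1}/\ell}$ and $\xi = e^{2\pi \sqrt{-1}/5}$. Let $\Gamma \subset U(5)$ be the group generated by
$$a = \mathrm{diag} (\epsilon, \epsilon^c, \epsilon^{c^2}, \epsilon^{c^3}, \epsilon^{c^4}), \qquad b(z_0, \ldots, z_4) = (z_1, \ldots, z_4, \xi z_0).$$
Then $bab^{-1} = a^c$ and $b^5 = \xi I$. The diagonal subgroup $\Gamma' = \langle a, \xi I \rangle$ is normal of index $5$ and acts freely on the sphere. An element $g \notin \Gamma'$ permutes the coordinate axes cyclically, and $g^5 = \xi^j I$ with $5 \nmid j$. So its eigenvalues are the five fifth roots of $\xi^j$, and its eigenvectors have no zero coordinate. In particular $\Gamma$ acts freely on the sphere.

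\begin{proposition} \label{propexample}
For this group, $\CC^5/\Gamma$ has no resolution of Fano type.
\end{proposition}
\begin{proof}
Suppose that $\pi: X \rightarrow \CC^5/\Gamma$ is one. Adding to $\Delta$ a general $\mathbb{Q}$-divisor equivalent to $-(K_X+\Delta)$, we may assume that $(X, \Delta)$ is klt with $K_X + \Delta \sim_{\mathbb{Q}} 0$. Then $\pi_* \Delta$ pulls back to an effective $\Gamma$-invariant divisor $B$ with $(\CC^5, B)$ klt.

The variety $X$ is simply connected \cite[Theorem 7.8]{K1}. By purity of the branch locus, the degree $5$ cover of $X$ defined by $\Gamma'$ is ramified along an exceptional divisor. So there is a divisor $P$ over $\CC^5$, lying above a divisor of $X$, whose inertia group is generated by an element $g \notin \Gamma'$. Let $e$ be the order of $g$. Divisors of $X$ have log discrepancy at most $1$, since $\Delta \ge 0$. By the ramification formula (see the proof of \cite[Proposition 5.20]{KM}), the log discrepancy of $P$ satisfies
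\begin{equation} \label{ld}
A_{(\CC^5, B)}(P) \le e.
\end{equation}

Let $Y$ be the blow-up of $\CC^5$ at the origin, $E_0 \cong \mathbb{P}^4$ its exceptional divisor and $B'$ the strict transform of $B$. The divisor $B_0 = B'|_{E_0}$ has degree $\mathrm{mult}_0 B<5$. The center of $P$ on $Y$ is fixed pointwise by $g$, so it is a point $x \in E_0$ given by an eigenline of $g$.

We claim that $\mathrm{mult}_x B_0<1/2$. If not, $B_0$ has multiplicity at least $1/2$ at every point of the orbit of $x$ under $\langle a \rangle$. By the theorem of Waldschmidt and Skoda \cite{Wa, Sk}, if an effective $\mathbb{Q}$-divisor of degree $d$ in $\mathbb{P}^4$ has multiplicity at least $\mu$ on a finite set, then the set lies on a hypersurface of degree at most $4d/\mu$. So some nonzero form of degree $40$ vanishes on the orbit, and we may take it to be an eigenvector of $a$. It is not a monomial, since $x$ has no zero coordinate. The exponents of two of its monomials differ by a nonzero $(k_0, \ldots, k_4) \in \mathbb{Z}^5$ with
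$$\sum k_i=0, \qquad \sum |k_i| \le 80, \qquad \sum k_i c^i \equiv 0 \bmod \ell.$$
Then $\sum k_i \xi^i$ is a nonzero element of the ideal $(\ell, \xi - c)$ of $\mathbb{Z}[\xi]$. Its norm is divisible by $\ell$ and is at most $80^4$. This contradiction proves the claim.

It follows that $(E_0, 2B_0)$ is klt at $x$. By inversion of adjunction \cite[Theorem 5.50]{KM}, $2 \ord_P B' < A_{(Y,E_0)}(P)$. The coefficient of $E_0$ in the log pull-back of $(\CC^5,B)$ is less than $1$, and hence
$$A_{(\CC^5,B)}(P) \ge A_{(Y,E_0)}(P) - \ord_P B' > \frac{1}{2} A_{(Y,E_0)}(P).$$
Ratios of linear eigenfunctions of $g$ give functions $y_1, \ldots, y_4$ with $g^* y_j = \xi^j y_j$ which, together with an equation of $E_0$, are coordinates centered at $x$. The element $g$ acts trivially on $P$ and by a primitive $e$-th root of unity on its conormal direction. So the numbers $\ord_P y_j$ are distinct positive multiples of $e/5$. Since $E_0 + \sum \{ y_j=0\}$ has normal crossings,
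$$A_{(Y,E_0)}(P) \ge \sum_{j=1}^4 \ord_P y_j \ge (1+2+3+4) \frac{e}{5} = 2e.$$
Thus $A_{(\CC^5,B)}(P)>e$, contradicting (\ref{ld}).
\end{proof}

By Theorem \ref{maintheorem}, these singularities nevertheless have scalar-flat K\"ahler ALE resolutions.

\end{document}
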